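\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\WF}{WF}
\newcommand{\RR}{\mathbb R}
\newcommand{\Ocal}{\mathcal O}
\newcommand{\Bcal}{\mathcal B}
\newcommand{\td}{\widetilde}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Spectral gap in higher dimensions]{Spectral gap for generic pinched manifolds of infinite volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension, an open and dense set of strictly $1/4$-pinched even asymptotically hyperbolic metrics has an essential spectral gap, with a logarithmic resolvent bound. The exceptional metrics have infinite codimension, and there are none if the fundamental group is free or a closed surface group. No pressure condition is imposed. This extends Tao's theorem for surfaces.
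\end{abstract}

\maketitle

\section{Introduction}
Bourgain--Dyatlov \cite{BD} proved that every convex cocompact hyperbolic surface has an essential spectral gap. Building on Vacossin \cite{Vac}, Tao \cite{Tao} extended this to asymptotically hyperbolic surfaces of variable negative curvature, and proposed higher dimensions for further study. His proof uses that the trapped set is topologically one dimensional. In higher dimensions this fails: the limit set can be a sphere or a Sierpi\'nski carpet. Here we treat generic pinched metrics in all dimensions, with no restriction on the topology or on the size of the trapped set.

Let $(X,g)$ be a connected even asymptotically hyperbolic manifold of dimension $d+1$. Thus $X$ is the interior of a compact manifold $\overline X$, and $g=x_1^{-2}(dx_1^2+g_1(x_1^2))$ near $\partial X$ for a boundary defining function $x_1$. We always assume negative sectional curvature. Let $\varphi^t$ be the geodesic flow, $K_0\subset SX$ its trapped set, and $A_t(v)=d\varphi^{-t}|_{E_u(v)}$ its derivative on the unstable bundle. We call $g$ \emph{bunched} if for some $t>0$
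\begin{equation}\label{e:bunched}
\|A_t(v)\|^2\,\|A_t(v)^{-1}\|<1\quad\text{for all }v\in K_0.
\end{equation}
Every surface is bunched. So is every strictly $1/4$-pinched metric, that is, one with curvature in $[-\kappa_2^2,-\kappa_1^2]$ where $\kappa_2<2\kappa_1$. Let $\Bcal$ be the set of bunched metrics. It is open in the topology of $C^\infty(\overline X)$ convergence of $x_1^2g$.

\begin{thm}\label{t:main}
There is an open and dense set $\Bcal_0\subset\Bcal$ with the following property. For $g\in\Bcal_0$ there are $\beta,C_0,C_1>0$ such that
\[
R(\lambda)=(-\Delta-d^2/4-\lambda^2)^{-1}:L^2_{\rm comp}(X)\to L^2_{\rm loc}(X)
\]
has no poles in $\{|\lambda|>C_0,\ \Im\lambda>-\beta\}$, and in this region, for $\chi\in C_c^\infty(X)$,
\begin{equation}\label{e:bound}
\|\chi R(\lambda)\chi\|_{L^2\to L^2}\le C_\chi|\lambda|^{-1-C_1\min(0,\Im\lambda)}\log|\lambda|.
\end{equation}
Moreover:
\begin{enumerate}
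\item For any smooth family $(g_p)_{p\in[0,1]^q}$ in $\Bcal$, with any $q$, there are arbitrarily $C^\infty$-small $\phi\in C_c^\infty(X)$ such that $e^{2\phi}g_p\in\Bcal_0$ for all $p$.
\item If $\pi_1(X)$ is free or is the fundamental group of a closed hyperbolic surface, the gap and \eqref{e:bound} hold for every $g\in\Bcal$.
\end{enumerate}
\end{thm}

Part (1) is the sense in which $\Bcal\setminus\Bcal_0$ has infinite codimension. For $d=1$, part (2) is the main theorem of \cite{Tao}. For $d=2$ it covers all bunched metrics on handlebodies and on manifolds of quasi-Fuchsian type.

The set $\Bcal_0$ is explicit. The unstable leaves of a bunched metric carry an invariant affine structure (Lemma~\ref{l:affine}). We call its complete straight lines \emph{horocycles}, and we let $\Bcal_0$ consist of the metrics satisfying the hypothesis of the next theorem.

\begin{thm}\label{t:criterion}
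If $g$ is bunched and $K_0$ contains no horocycle, then the gap and \eqref{e:bound} hold.
\end{thm}

The proof is by contradiction and does not quote a fractal uncertainty principle. We restrict a slowly decaying resonant state to a typical unstable leaf and take a limit. This gives a nonzero distribution supported in a slice of the trapped set, whose Fourier transform is supported in a tangent set of the limit set. A form of Holmgren's theorem then produces a trapped horocycle. A random perturbation at one small scale removes all trapped horocycles at once.

Gaps under the pressure condition go back to Ikawa \cite{Ik}, and Nonnenmacher--Zworski \cite{NZ} proved them in general. Zworski \cite[Conjecture 3]{Zw} conjectured that hyperbolicity of the trapped set is enough. The approach through the fractal uncertainty principle is due to Dyatlov--Zahl \cite{DZa}. Cohen \cite{Co} proved this principle for line porous sets in higher dimensions; see \cite{BF} for a short proof and \cite{JZZ} for a quantitative one. The closest earlier result to Theorem~\ref{t:criterion} is \cite[Theorem A.1]{Tao}, which gives a gap in constant curvature when the limit set contains no round circle. In constant curvature that is exactly our hypothesis. Cunningham \cite{Cu} proved a complex hyperbolic analogue. The idea that horocycles govern line porosity comes from \cite{Tao} and Kim--Miller \cite{KM}. For surfaces, Wang \cite{Wa} removed evenness from the bound on the real axis.

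We fall short of a gap for all negatively curved metrics in two ways. We cannot remove bunching, which makes the unstable foliation $C^1$. Apart from part (2), we also do not treat metrics with trapped horocycles, such as those with a closed totally geodesic surface.

\section{Geometric and microlocal preliminaries}

\subsection{Horospheres}
Write $X=\Gamma\backslash\td X$ and let $\Lambda\subset\partial_\infty\td X$ be the limit set. The curvature lies in an interval $[-\kappa_2^2,-\kappa_1^2]$ with $\kappa_1>0$, and all its covariant derivatives are bounded. We identify vectors with covectors and use the same notation for objects on $X$ and their lifts. Let $\pi$ be the base point projection and $v^\pm$ the endpoints of the geodesic through $v$. The outgoing and incoming sets are $\Gamma_\pm=\{v:v^\mp\in\Lambda\}$, and $K_0=\Gamma_+\cap\Gamma_-$.

For $v\in S_x\td X$ let $b_v$ be the Busemann function of $v^-$ with $b_v(x)=0$ and $\nabla b_v(x)=v$. Its derivatives of each order are uniformly bounded, and $\kappa_1\le\nabla^2b_v\le\kappa_2$ on $(\nabla b_v)^\perp$. We identify the unstable leaf $W^u(v)$ with $\{b_v=0\}$, and $E_u(v)$ with $v^\perp$. If $\vartheta$ is the angle between $\nabla b_v$ and $\nabla b_w$, then along the flow of $\nabla b_v$
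\begin{equation}\label{e:angle}
-\kappa_2\le\tfrac{d}{dt}\log\tan(\vartheta/2)\le-\kappa_1 .
\end{equation}
Also, $\vartheta$ is small exactly at points far from the geodesic joining $v^-$ and $w^-$. So smallness of $\vartheta$ at two points a bounded distance apart is uniformly equivalent.

From now on $g$ is bunched. Then there is $\kappa>0$ with
\begin{equation}\label{e:bunched2}
\|A_t(v)\|^2\|A_t(v)^{-1}\|\le Ce^{-\kappa t}\qquad\text{for all }v\in SX,\ t\ge0.
\end{equation}
Indeed, the left side is submultiplicative. A geodesic meets a large convex compact set in one interval, and all but a bounded part of that interval is spent near $K_0$. Outside the compact set the curvature is close to $-1$.

\begin{lem}\label{l:affine}
There are $\Gamma$-equivariant diffeomorphisms $H_v:W^u(v)\to v^\perp$ with $H_v(v)=0$ and $dH_v(v)=I$, such that
\[
H_{\varphi^{-t}v}\circ\varphi^{-t}=A_t(v)H_v,\qquad H_{v'}\circ H_v^{-1}\text{ is affine for }v'\in W^u(v).
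\]
On bounded sets $H_v^{\pm1}$ satisfy uniform $C^k$ bounds, each involving finitely many derivatives of $g$. They depend continuously on $v$ and $g$.
\end{lem}
This is the nonstationary linearization of Guysinsky--Katok and Sadovskaya; see \cite[Theorem 2.1]{Ka}. It is stated there for compact manifolds, but only uniform bounds are used: $H_v$ is the limit of $A_n(v)^{-1}\circ\exp^{-1}\circ\varphi^{-n}$, and by \eqref{e:bunched2} consecutive terms differ by $\Ocal(e^{-\kappa n/2})$ in each $C^k$.

A horocycle is the preimage under $H_v$ of an affine line. Put
\[
Z_v=H_v(W^u(v)\cap\Gamma_-)\subset v^\perp .
\]
The set $\{(v,z):z\in Z_v\}$ is closed and invariant under the linearized flow. If some $Z_v$ contains a line, then flowing forward and taking a limit gives a horocycle in $K_0$. So \emph{$g\in\Bcal_0$ if and only if no $Z_v$ contains a line.}

\subsection{Phase functions}
Define $y_v:\td X\to v^\perp$ by moving along a geodesic issuing from $v^-$ to $\{b_v=0\}$ and applying $H_v$. Then $Y_v=y_v+b_v\,v$ is a diffeomorphism from $\td X$ to $T_x\td X$. For $\xi\in T_x^*\td X$ put $\psi_\xi=|\xi|\,b_{\xi/|\xi|}$, with $\psi_0=0$.

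\begin{lem}\label{l:phase}
For all $k,T$, uniformly in $\xi=|\xi|v$,
\begin{equation}\label{e:linear}
\psi_{\xi+\eta}-\psi_\xi=\langle\eta,Y_v\rangle+o(|\eta|)\quad\text{in }C^k(B(x,T))\text{ as }|\eta|/|\xi|\to0.
\end{equation}
\end{lem}
\begin{proof}
By homogeneity it suffices to show that $\psi:=b_w-b_v$ equals $\langle w-v,y_v\rangle+o(|w-v|)$ as $w\to v$ in $S_x\td X$. Fix $t_0$ so large that $A=A_{t_0}$ satisfies $\|A\|\le\frac18$ and $\|A\|^2\|A^{-1}\|\le\frac18$ everywhere. Let $\psi_j$ be the restriction of $\psi$ to the horosphere through $\varphi^{-jt_0}v$, written in the chart of Lemma~\ref{l:affine}. On the unit ball of this chart put
\[
n_j=\sup|\nabla\psi|,\qquad p_j=\inf|d\psi_j|,\qquad q_j=\max_{2\le l\le k+2}\sup|d^l\psi_j| .
\]
The eikonal equations give $(\nabla b_v+\frac12\nabla\psi)\cdot\nabla\psi=0$. In particular $n_j\le C(p_j+q_j)$ when $n_j\le1$. Moreover $\psi_j=\psi_{j+1}\circ G_j$, where $G_j$ is the holonomy of the vector field $\nabla b_v+\frac12\nabla\psi$.

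Suppose $n_{j+1}\le\eps$, with $\eps$ small. By \eqref{e:angle} we have $n_j\le n_{j+1}/2$, and $|\nabla\psi|\le n_{j+1}$ on the forward flowout of the unit ball. Interpolating with the uniform bounds on higher derivatives gives $\|G_j-A\|_{C^{k+2}}\le Cn_{j+1}^{1/2}$. By the chain rule,
\begin{align*}
p_j&\ge(\|A^{-1}\|^{-1}-Cn_{j+1}^{1/2})\,p_{j+1},\\
q_j&\le\|A\|^2q_{j+1}+Cn_{j+1}^{1/2}(p_{j+1}+q_{j+1}).
\end{align*}
Hence $q_j/p_j\le\frac12\,q_{j+1}/p_{j+1}+Cn_{j+1}^{1/2}$.

Let $J$ be the last index with $n_J\le\eps$. Then $q_J\le C$. Also $p_J\ge c(\eps)$, since $n_{J+1}>\eps$. As $w\to v$ we have $J\to\infty$, so $q_j/p_j\to0$ for each fixed $j$.

Choose $j$ such that the forward flowout of the ball of radius $1/2$ at level $j$ contains $B(x,T+1)$. On $B(x,T)$ we have $\psi=\psi_j\circ G$ with $G\to A_{jt_0}(v)y_v$ in $C^k$. So $\psi$ is an affine function of $y_v$, up to an error that is small relative to its slope. The conditions $\psi(x)=0$ and $\nabla\psi(x)=w-v$ identify this function.
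\end{proof}

Integrating \eqref{e:linear} in $\xi$ shows that $\xi\mapsto\psi_\xi$ is Lipschitz with values in $C^k(B(x,T))$. If $\xi'=d\psi_\xi(x')$, then $\psi_{\xi'}-\psi_\xi$ is constant. So the map $\xi\mapsto\xi'$ has an inverse of the same form and is bi-Lipschitz. Thus on $B(x,T)$
\begin{equation}\label{e:lip}
\|\psi_\xi-\psi_\eta\|_{C^k}\le C|\xi-\eta|,\qquad|\nabla(\psi_\xi-\psi_\eta)|\ge c|\xi-\eta| .
\end{equation}

\subsection{Input from Vasy's method}
We use the semiclassical notation of \cite[Appendix E]{DZ}. Vasy \cite{Va} constructs a compact manifold with boundary $X_1\supset X$ and a family $P(z)$, Fredholm of index $0$ from its domain in $\bar H^1_h(X_1)$ to $L^2(X_1)$, for $|z|\le h/4$. On $X$,
\[
P(z)=F_2\big(h^2(-\Delta-d^2/4)-(1+z)^2\big)F_1,
\]
where $F_j$ are functions with $F_j^{\pm1}$ locally bounded uniformly in $h$. When $P(z)$ is invertible, $R((1+z)/h)=h^2F_1P(z)^{-1}F_2$ on $X$. We need the following consequence of \cite[Theorems 5.34 and 5.35]{DZ}; see also \cite[\S2.2]{Tao}.

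\begin{prop}\label{p:vasy}
Suppose $\|\td u\|_{\bar H_h^1}=1$ and $\|P(z)\td u\|_{L^2}=\Ocal(h^\infty)$ along a sequence $h\to0$. Then $u=F_1\td u|_X$ is bounded in $L^2_{\rm loc}$ and does not tend to $0$ there. Moreover
\begin{equation}\label{e:outgoing}
\|Bu\|_{L^2}=\Ocal(h^\infty)\quad\text{for compactly supported }B\in\Psi^0_h(X)\text{ with }\WF_h(B)\cap\Gamma_+=\varnothing .
\end{equation}
\end{prop}

\section{Resonant states along unstable leaves}

Call $u=u_h$ an \emph{undamped sequence} if it is bounded in $L^2_{\rm loc}(X)$, does not tend to $0$, satisfies \eqref{e:outgoing}, and solves
\begin{equation}\label{e:helm}
(-\Delta-\mu^2)u=\Ocal_{L^2_{\rm loc}}(h^\infty),\qquad\mu=h^{-1}+o(1)\in\mathbb C.
\end{equation}
We pass to subsequences freely. Any semiclassical measure of $u$ is locally finite, flow invariant and supported in $\Gamma_+$. Since backward orbits in $\Gamma_+$ approach $K_0$, it is supported in $K_0$. Therefore
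\begin{equation}\label{e:noleak}
u\to0\quad\text{in }L^2_{\rm loc}(X\setminus\pi(K_0)).
\end{equation}
The goal of this section is the following statement.

\begin{prop}\label{p:limit}
Let $u$ be an undamped sequence. Then there are unit vectors $v_h\to v\in\Gamma_+$, numbers $\tau_h\in[\frac1{2h},\frac2h]$, and a nonzero $f\in\mathcal S'(v^\perp)$ such that
\[
\supp f\subset Z_v,\qquad\supp\hat f\subset\Sigma .
\]
Here $\Sigma\subset v^\perp$ is the set of limits of $\tau_h(w_h-v_h)$, where $w_h\in\Gamma_+$ has the same base point as $v_h$.
\end{prop}

\subsection{A basis of plane waves}
For $\xi\in T_x^*\td X$ and $a\in C_c^\infty(\td X)$ put
\[
\hat u(\xi;a)=\int_{\td X}u\,a\,e^{-i\psi_\xi}\,d\mathrm{vol}.
\]
By \eqref{e:lip} and integration by parts, amplitudes supported in $B(x,T)$ satisfy
\begin{equation}\label{e:ibp}
|\langle ae^{i\psi_\xi},a'e^{i\psi_\eta}\rangle|\le C\|a\|_{C^N}\|a'\|_{C^N}\langle\xi-\eta\rangle^{-N}.
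\end{equation}
Schur's test, applied with amplitudes depending on $\xi$, then gives for open $\Omega\subset B(x,T)$
\begin{equation}\label{e:bessel}
\int_{T_x^*\td X}\sup\big\{|\hat u(\xi;a)|^2:a\in C_c^\infty(\Omega),\ \|a\|_{C^{d+2}}\le1\big\}\,d\xi\le C_T\|u\|^2_{L^2(\Omega)} .
\end{equation}
The converse estimate is a stability result for exponential bases, in the spirit of Paley--Wiener.

\begin{lem}\label{l:basis}
There are $\delta\in(0,\frac12)$ and radial cutoffs $\chi_x\in C_c^\infty(B(x,2\delta))$, equal to $1$ on $B(x,\delta)$, such that $m_0(\xi):=|\hat u(\xi;\chi_x)|$ satisfies
\begin{equation}\label{e:lower}
\|u\|^2_{L^2(B(x,\delta))}\le C\int_{T_x^*\td X}m_0(\xi)^2\,d\xi .
\end{equation}
Moreover, for $a\in C_c^\infty(B(x,T))$ and $N\ge d+2$,
\begin{equation}\label{e:expand}
|\hat u(\xi;a)|\le C_{N,T}\|a\|_{C^N}\int_{\dist(x',\supp a)\le\delta}\int_{T^*_{x'}\td X}\frac{m_0(\eta)}{\langle\eta-d\psi_\xi(x')\rangle^{N}}\,d\eta\,dx' .
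\end{equation}
\end{lem}
\begin{proof}
Write normal coordinates at $x$ as $\delta z$ with $z\in Q=[-\pi,\pi]^{d+1}$. Fix $\chi_1\in C_c^\infty(Q^\circ)$ equal to $1$ for $|z|\le2$. Given $\eta_0$, put $\eta_n=\eta_0+n/\delta$ for $n\in\mathbb Z^{d+1}$, and
\[
w_n(z)=\chi_1(z)\big(\psi_{\eta_n}(\delta z)-\delta\eta_n\cdot z\big),\qquad e_n=|Q|^{-1/2}e^{i\delta\eta_n\cdot z+iw_n}.
\]
By \eqref{e:lip} and Taylor's formula, $\|w_n-w_{n'}\|_{C^k}\le C_k\delta|n-n'|$. Integrate by parts on the torus. The first integration gains a factor $\delta$, because it involves second derivatives of the phase. So the Gram matrix $G$ of $(e_n)$ satisfies
\[
|G_{nn'}-I_{nn'}|\le C_N\delta\langle n-n'\rangle^{-N}.
\]
Fix $\delta$ so small that this forces $\|G-I\|\le\frac12$. Commuting repeatedly with multiplication by $n$ shows that $G^{-1}$ also decays rapidly off the diagonal.

We claim that $(e_n)$ is complete. Define $w_n^M$ like $w_n$, but with $\eta_n$ replaced by the nearest point of $\{|\eta|\le M\}$. Replace $w_n$ by $sw_n^M$, where $0\le s\le1$. The Gram estimate persists, so the resulting synthesis operators $T_s:\ell^2\to L^2(Q)$ are uniformly bounded below. They are norm continuous in $s$ by Schur's test, since the $w_n^M$ are bounded in $C^\infty$. As $T_0$ is unitary, $T_1$ is invertible, and $\|F\|^2\le2\|T_1^*F\|^2$. For $F\in C_c^\infty(Q^\circ)$ the contribution of the indices with $|\eta_n|>M$ tends to $0$ as $M\to\infty$. Thus $\|F\|^2\le2\sum|\langle F,e_n\rangle|^2$, which proves the claim.

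Apply this inequality to $\chi_xu$ times the volume density, and average over $\eta_0$ in a fundamental cell. This gives \eqref{e:lower}.

If $\supp a\subset B(x,\delta)$, expand $\bar ae^{i\psi_\xi}=\sum c_ne_n$. By \eqref{e:ibp} and the decay of $G^{-1}$ we have $|c_n|\le C\|a\|_{C^N}\langle\xi-\eta_n\rangle^{-N}$. Multiply the expansion by $\chi_x$, pair with $u$, and average over $\eta_0$. This bounds $|\hat u(\xi;a)|$ by the inner integral in \eqref{e:expand} at $x'=x$. A continuous partition of unity gives the general case.
\end{proof}

\subsection{Localization near the outgoing set}
Let $\theta(\xi)$ be the angle between $\xi$ and $\Gamma_+\cap S_x\td X$. Put $\rho(\xi)=|\xi|\theta(\xi)$ and $\rho_h=\min(\rho,h^{-1})$. The function $\rho$ is Lipschitz on each fibre. By \eqref{e:lip}, $\rho(d\psi_\xi(x'))$ is comparable to $\rho(\xi)$ when $\dist(x,x')$ is bounded. We integrate on $T^*X$ with the Liouville measure.

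\begin{lem}\label{l:weight}
For every compact $W\subset X$ and every $N$, $\int_{T^*W}\langle\rho_h\rangle^{N}m_0^2\le C_{N,W}$.
\end{lem}
\begin{proof}
We may assume that $W$ contains the $2$-neighbourhood of $\pi(K_0)$. By \eqref{e:outgoing}, \eqref{e:bessel} and nonstationary phase, for each $\eps>0$ the region where $\theta\ge\eps$ or $h|\xi|\notin[\frac12,2]$ contributes $\Ocal(h^\infty)$ to $\int m_0^2$.

Take $\xi$ outside this region and put $\tau=|\xi|$. Geometric optics gives a solution $a(t,\cdot)e^{-i(\psi_\xi-\tau t)}$ of the wave equation, modulo $\Ocal(h^\infty)$ on bounded time intervals. Its amplitude is bounded in $C^\infty$, and its support is transported by $\nabla b_{\xi/\tau}$. By \eqref{e:helm}, its Wronskian with $e^{-i\mu t}u$ is constant modulo $\Ocal(h^\infty)$. This Wronskian equals
\[
i(\tau+\mu)e^{i(\tau-\mu)t}\,\hat u(\xi;a_t),\qquad a_t=a+\frac{\partial_ta}{i(\tau+\mu)} .
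\]
Choose the initial values of $a$ order by order so that $a_0=\chi_x+\Ocal(h^\infty)$. For fixed $t>0$ we obtain
\begin{equation}\label{e:transport}
m_0(\xi)\le2|\hat u(\xi;a_{-t})|+\Ocal(h^\infty).
\end{equation}

Choose $t$ large and then $\eps$ small. Backward orbits in $\Gamma_+$ approach $K_0$, so every $x'$ within $\delta$ of $\supp a_{-t}$ lies in $W$. By \eqref{e:angle}, such $x'$ also satisfy $\rho(d\psi_\xi(x'))\ge4\rho(\xi)$.

Let $\mathcal F(R)$ be the integral of $m_0^2$ over $T^*W\cap\{\rho\ge R\}$. Insert \eqref{e:expand} into \eqref{e:transport}, with $\rho(\xi)\ge R$. If $|\eta-d\psi_\xi(x')|\le cR$ then $\rho(\eta)\ge2R$. For these $\eta$ we use \eqref{e:expand} with exponent $d+2$. For the other $\eta$ we use a large exponent, together with \eqref{e:bessel}. Schur's test gives
\[
\mathcal F(R)\le C'\mathcal F(2R)+C_NR^{-N},\qquad1\le R\le10/h,
\]
where $C'$ is independent of $N$. Since $\mathcal F(10/h)=\Ocal(h^\infty)$, iteration yields $\mathcal F(R)\le C_NR^{-N}$ in this range for all large $N$.
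\end{proof}

\subsection{The limiting distribution}
\begin{proof}[Proof of Proposition~\ref{p:limit}]
\textbf{Step 1: Choose a leaf.}
Fix $N$ with $2N\kappa_1>(d+2)\kappa_2+1$, and put $k=N+d+2$. Fix $D$ such that $\{|Y_v|\le2\}\subset B(\pi v,D-1)$ for all $v$. We define three functions of $\xi\in T_x^*X$ as suprema of $|\hat u(\xi;a)|$:
\begin{itemize}
\item for $m(\xi)$, take $\supp a\subset B(x,D)$ and $\|a\|_{C^k}\le1$;
\item for $M_T(\xi)$, take $\supp a\subset B(x,T)$ and $\|a\|_{C^{d+2}}\le1$;
\item for $M_T'(\xi)$, require in addition that $\dist(\supp a,\pi(K_0))>1$.
\end{itemize}
Let $W$ be a compact neighbourhood of $\pi(K_0)$. Let $W'$ be a compact neighbourhood of the projection of all backward orbits of $\Gamma_+\cap SW$. On $T^*W'$ put
\[
S(\xi)=m(\xi)^2+\int_{T_x^*X}\langle\xi-\eta\rangle^{-d-2}\langle\rho_h(\eta)\rangle^{2N}m(\eta)^2\,d\eta,
\]
and put $S=0$ elsewhere. By \eqref{e:expand} and Lemma~\ref{l:weight}, $\int S\le C$. By \eqref{e:bessel} and \eqref{e:noleak}, $\int_{T^*W}M_T^2\le C_T$ and $\int_{T^*W}M_T'^2\to0$.

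By \eqref{e:lower} and Lemma~\ref{l:weight}, for large $L$ the region
\[
\mathcal R=\{\xi\in T^*W:\rho(\xi)\le L,\ \tfrac12\le h|\xi|\le2\}
\]
satisfies $\int_{\mathcal R}m_0^2\ge c>0$. For a suitable sequence $\eps_h\to0$, the function
\[
\mathcal E=h^{d+1}+\sum_{T\ge1}\frac{M_T^2+\eps_h^{-1}M_T'^2}{2^TC_T}+\sum_{j\ge0}e^{-j}S\circ\varphi^{-j}
\]
has bounded integral over $\mathcal R$. Here we used that the flow preserves the Liouville measure. Hence there is $\xi_h=\tau_hv_h\in\mathcal R$, with $|v_h|=1$, such that
\begin{equation}\label{e:select}
\mathcal E(\xi_h)\le Cm_0(\xi_h)^2 .
\end{equation}
We may assume $v_h\to v\in\Gamma_+$, and we identify nearby fibres by parallel transport. We may also assume that the rescaled sets defining $\Sigma$ converge locally in the Hausdorff sense. Then $\rho(\xi_h+\zeta+sv)\to\dist(\zeta,\Sigma)$ locally uniformly in $\zeta\in v^\perp$ and $s\in\RR$.

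\smallskip\noindent\textbf{Step 2: Pass to the limit.}
By \eqref{e:select}, the functions $F_h=e^{-i\psi_{\xi_h}}u/m_0(\xi_h)$ have a limit $F\in\mathcal D'(\td X)$. It satisfies $|\langle F,\chi_{\pi v}\rangle|=1$ and vanishes at distance greater than $1$ from $\pi(K_0)$. Since $m_0(\xi_h)^2\ge ch^{d+1}$, equation \eqref{e:helm} gives
\[
\sigma_hF_h-i\big(\nabla b_{v_h}\cdot\nabla+\tfrac12\Delta b_{v_h}\big)F_h\to0,\qquad\sigma_h=\frac{\tau_h^2-\mu^2}{2\tau_h}.
\]
As $F\ne0$, the numbers $\sigma_h$ are bounded. We may assume $\sigma_h\to\sigma\in\RR$.

Use the coordinates $(y,t)=(y_v,b_v)$ and write $d\mathrm{vol}=J\,dy\,dt$. Then $\partial_t\log J=\Delta b_v$, so
\[
J^{1/2}F=e^{-i\sigma t}f(y),\qquad0\ne f\in\mathcal D'(v^\perp).
\]
If $y\notin Z_v$, the corresponding geodesic escapes to infinity in $X$, so $f$ vanishes near $y$. Thus $\supp f\subset Z_v$.

\smallskip\noindent\textbf{Step 3: Growth and spectrum.}
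Put $A_j=A_j(v)$, $v_j=\varphi^{-j}v$ and $\xi_{h,j}=\varphi^{-j}\xi_h$. For fixed $j$ and small $h$ we have $\xi_{h,j}\in T^*W'$. The chart $Y_{v_j}$ has coordinates $(A_jy,t+j)$, and its volume density $J/|\det A_j|$ is bounded above and below on $\{|Y_{v_j}|\le2\}$, with bounded derivatives.

Let $a$ be smooth and supported in the unit ball of $v_j^\perp$. Let $\eta=\eta'+sv_j$ with $\eta'\perp v_j$ and $|s|\le1$, and put $\zeta=A_j^{\mathsf T}\eta'$. We compute pairings with $f$ by testing $F$ near $t=-j$. By \eqref{e:linear}, $\psi_{\xi_{h,j}+\eta}-\psi_{\xi_{h,j}}\to\zeta\cdot y+s(t+j)$. Therefore
\begin{equation}\label{e:test}
|\langle f,a(A_jy)e^{-i\zeta\cdot y}\rangle|\le C|\det A_j|^{-1/2}\|a\|_{C^k}\liminf_{h\to0}\frac{m(\xi_{h,j}+\eta)}{m_0(\xi_h)} .
\end{equation}
For $\eta=0$ the last factor is at most $Ce^{j/2}$, by \eqref{e:select}. The singular values of $A_j$ lie in $[e^{-\kappa_2j},e^{-\kappa_1j}]$, so $f$ is tempered.

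By \eqref{e:linear}, the differential of $\psi_{\xi_{h,j}+\eta}$ at $\pi v_h$ is $\xi_h+\zeta+sv+o(1)$. Flowing this covector back for time $j$ and using \eqref{e:angle}, we get
\[
\liminf_{h\to0}\rho_h(\xi_{h,j}+\eta)\ge ce^{\kappa_1j}\dist(\zeta,\Sigma).
\]
Now fix $a$ equal to $1$ near $0$, put $f_j=a(A_jy)f$, and let $E\subset v^\perp\setminus\Sigma$ be compact. Square \eqref{e:test} and integrate over $\zeta\in E$ and $|s|\le1$. Here $d\zeta=|\det A_j|\,d\eta'$ and $|\eta|\le C_Ee^{\kappa_2j}$. Fatou's lemma and the bound $S(\xi_{h,j})\le Ce^jm_0(\xi_h)^2$ give
\[
\int_E|\hat f_j|^2\,d\zeta\le C_E\,e^{(1+(d+2)\kappa_2-2N\kappa_1)j}\to0 .
\]
Since $f_j\to f$ in $\mathcal S'$, we conclude that $\supp\hat f\subset\Sigma$.
\end{proof}

\subsection{A uniqueness lemma}
A unit vector $\nu$ is an \emph{exterior normal} of a closed set if the set contains a point $y_0$ and is disjoint from an open ball $B(y_0+r\nu,r)$. The next lemma is a variant of Holmgren's theorem \cite[Theorem 8.5.6]{Ho}; compare Shapiro \cite{Sh}. We include a proof because we need it along arbitrary sequences of frequencies.

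\begin{lem}\label{l:holmgren}
Let $0\ne f\in\mathcal S'(\RR^d)$. If $\nu$ is an exterior normal of $\supp f$, then $\dist(s\nu,\supp\hat f)=o(|s|)$ as $s\to\pm\infty$. If $\supp f$ contains no line, its exterior normals span $\RR^d$.
\end{lem}
\begin{proof}
After a translation, $0\in\supp f$ and $\nu\cdot y\le C|y|^2$ on $\supp f$. Suppose that $\supp\hat f$ misses $B(\pm t\nu,2\eps t)$ for a fixed sign, some $\eps\in(0,\frac12)$, and a sequence $t\to\infty$. For $z=s+i\sigma$ with $|s|,|\sigma|\le2$, and for $|p|\le\delta$, put
\[
G(z,p)=\langle f,\exp(-itz\,\nu\cdot y-t|y-p|^2)\rangle .
\]
We may cut off the test function to the $1/t$-neighbourhood of $\supp f$, at the cost of a power of $t$. So for some $M$ the subharmonic function $V(z)=t^{-1}\log(t^{-M}|G(z,p)|)-\delta^2$ satisfies, for large $t$,
\[
V\le\sigma^2\quad\text{everywhere},\qquad V\le0\quad\text{for }0\le\sigma\le1/(4C).
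\]
For real $z$ the Fourier transform of the test function is a Gaussian of width $\sqrt t$. Hence $V\le-\eps^2/5$ on the interval $|s\mp1|\le\eps$, $\sigma=0$.

Compare $V$ with the harmonic measure of this interval in the upper rectangle. Hopf's lemma gives $V\le-c\sigma$ for $\sigma\ge0$ and $|z|\le r_0$, where $c$ and $r_0$ do not depend on $t,p,\delta$. Averaging over a small circle $|z|=r$ gives $V(0)\le-cr/\pi+r^2<0$.

For small $\delta$ it follows that $|G(0,p)|\le e^{-c't}$ for all $|p|\le\delta$. But $(t/\pi)^{d/2}G(0,\cdot)\to f$, so $f$ vanishes near $0$. This is a contradiction.

Finally, suppose all exterior normals are orthogonal to some $e\ne0$. At almost every point, the gradient of $\dist(\cdot,\supp f)$ is zero or an exterior normal. So this Lipschitz function is constant along $e$, and $\supp f$ is a union of lines.
\end{proof}

\section{Structure of the trapped set for generic metrics}

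\begin{prop}\label{p:generic}
The set $\Bcal_0$ is open and satisfies part (1) of Theorem~\ref{t:main}. In particular it is dense in $\Bcal$.
\end{prop}

Along a convergent sequence of metrics the trapped sets stay in a fixed compact set. By Lemma~\ref{l:affine}, a limit of trapped horocycles is then a trapped horocycle. This proves openness.

Now fix a family $(g_p)$. Choose $W=\{x_1\ge\eps_0\}$ so large that it contains the $2$-neighbourhood of every $\pi(K_0)$, and so that the level sets of $x_1$ outside its interior are strictly convex. We consider the metrics $e^{2\phi}g_p$ with $\phi$ supported near $W$ and small in $C^r$, where $r$ is large. They are bunched, and all constants below are uniform over them. We identify their unit sphere bundles by rescaling.

The first lemma is a uniform version of the escape estimate of Bowen--Ruelle \cite{BR}.

\begin{lem}\label{l:escape}
There is $\gamma>0$ such that the set of vectors whose geodesics stay in $W$ during $[0,n]$ has volume at most $Ce^{-\gamma n}$.
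\end{lem}
\begin{proof}
Put $W_1=\{x_1\ge\eps_0/2\}$ and fix $x$ over $W$. Let $V(t)$ be the measure of the set of $v\in S_x\td X$ with $\exp(tv)\in W_1$. It is nonincreasing, by convexity.

Let $\omega=dv\,dt$ in polar coordinates at $x$. For $t\ge1$, the logarithm of its density with respect to the volume has bounded gradient. Indeed, $\nabla^3\dist(x,\cdot)$ is bounded there, and spheres contract exponentially towards $x$.

Every point over $W_1$ lies within a bounded distance of a ball of fixed radius over $W_1\setminus W$. Every geodesic spends a bounded time over $W_1\setminus W$. So for a constant $D$ and all $n\ge D+1$,
\[
I(n):=\int_n^\infty V\,dt\le C\,\omega\big((W_1\setminus W)\cap\{t\ge n-D\}\big)\le C'V(n-D).
\]
Thus $I(n)\le C'(I(n-D-1)-I(n))$. Hence $I$, and with it $V$, decays exponentially.
\end{proof}

Next we find many points on a trapped horocycle whose geodesics can be perturbed separately.

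\begin{lem}\label{l:points}
Fix $m\in\mathbb N$ and $A\ge1$. Let $\eps$ be small and $n=A\log(1/\eps)$. Let $\ell:[0,1]\to K_0$ be an affinely parametrized horocyclic segment with $|\ell'(0)|=1$. Then there are $s_i=s_0+i\sigma\in[0,1]$, $0\le i\le m$, and $t_i\in[0,1]$ such that the geodesics $c_i(t)=\pi\varphi^t\ell(s_i)$ in $X$ satisfy
\[
\dist(c_j(t),c_i(t_i))>\eps^{3/4}\quad\text{for }1\le i,j\le m,\ |t|\le n,
\]
unless $j=i$ and $|t-t_i|\le\eps^{3/4}$.
\end{lem}
\begin{proof}
Lift $\ell$ to $S\td X$ and put $\delta=\eps^{1/3}$. Call $(s,s')$ \emph{bad} if
\begin{equation}\label{e:bad}
\dist\big(\alpha\,\ell(s),\pm\varphi^t\ell(s')\big)\le\delta\quad\text{for some }|t|\le n+2,\ \alpha\in\Gamma,
\end{equation}
where $\alpha\ne1$ is required when $s=s'$. The curve $\ell$ is uniformly transversal to the flow. So a given orbit in $S\td X$ is $\Ocal(\delta)$-close to $\ell(s)$ only for $s$ in an interval of length $\Ocal(\delta)$. For fixed $s'$ only $\Ocal(n)$ elements $\alpha$ can occur in \eqref{e:bad}. Hence the bad pairs have measure $\Ocal(n\delta)$.

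We claim that the set of $s$ with $(s,s)$ bad also has measure $\Ocal(n\delta)$. If \eqref{e:bad} holds with $s=s'$, then each of $\ell(s)$ and $\varphi^t\ell(s)$ is $\Ocal(\delta)$-close to a geodesic determined by $\alpha$ and the sign. For the sign $+$ this is the axis of $\alpha$, by the Anosov closing lemma. For the sign $-$, let $o$ be the common backward endpoint of $\ell$. By local product structure, the two geodesics are those from $o$ to $\alpha^{-1}o$ and from $o$ to $\alpha o$.

Restrict $t$ to $[l,l+1]$ with $l\in\mathbb Z$. Cut $[0,1]$ into intervals whose images under $\varphi^{\max(l,0)}\circ\ell$ have length comparable to $1$. On each interval this map has bounded distortion, by Lemma~\ref{l:affine}. For each interval only $\Ocal(1)$ elements $\alpha$ can occur, and each excludes a fraction $\Ocal(\delta)$ of it. Summing over $l$ proves the claim.

Choose $(s_0,\sigma)$ uniformly in $[0,\frac12]\times[0,\frac1{2m}]$. With probability $1-\Ocal_m(n\delta)$, no pair $(s_i,s_j)$ is bad. Fix such a choice and fix $i$. Apart from $c_i$ itself, only $\Ocal(mn)$ lifts of the segments $c_j([-n,n])$ come near the lift of $c_i([0,1])$. Each stays $\eps^{3/4}$-close to $c_i$ only for a time $\Ocal(\eps^{3/4}/\delta)$, since otherwise the two directions would agree closely enough to make $(s_i,s_j)$ bad. The excluded times have total length $o(1)$, so $t_i$ exists.
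\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:generic}]
\textbf{Step 1: The perturbation.}
Take a maximal $\eps/10$-separated set $\{x_B\}\subset W$ for $g_0$, and let $B=B(x_B,\eps)$. Fix $\chi\ge0$ supported in the unit ball of $\RR^{d+1}$ and equal to $1$ on the ball of radius $\frac12$. Put
\[
\phi(x)=\eps^{r+1}\sum_B(\chi\,\theta_B)\big(\exp_{x_B}^{-1}(x)/\eps\big),
\]
where the $\theta_B$ are polynomials of degree at most $2$ whose coefficients are independent and uniform in $[-1,1]$. Then $\|\phi\|_{C^r}\le C\eps$. We show that the probability that some $e^{2\phi}g_p$ has a trapped horocycle tends to $0$ as $\eps\to0$.

\smallskip\noindent\textbf{Step 2: Reduction to finitely many events.}
Over $W$, the time $t$ flow is $Ce^{C_2t}$-Lipschitz in the initial vector and in $p$. Fix $k$ with $(k+1)\kappa_1>2C_2+2$. These constants depend only on $C^3$ bounds for the metrics. We take $r$ so large that the charts $H_v^{-1}$ have uniform $C^{k+1}$ bounds.

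Suppose there is a trapped horocycle. Apply Lemma~\ref{l:points}, with $m$ and $A$ to be chosen, and pick balls $B_i$ with centres within $\eps/10$ of $c_i(t_i)$. These balls are disjoint. The curve $s\mapsto\varphi^{-n}\ell(s_0+m\sigma s)$, $s\in[0,1]$, is an affine segment of length $\Ocal(e^{-\kappa_1n})$. In one of finitely many coordinate charts it is therefore within $Ce^{-(k+1)\kappa_1n}$ of a polynomial curve of degree $k$ with bounded coefficients.

Round these coefficients, and also $p$, to a grid of mesh $e^{-(2C_2+2)n}$. This gives a polynomial curve $\mathcal P$ and a parameter $p'$. There are at most $e^{C_3n}$ possible pairs $(\mathcal P,p')$, where $C_3$ does not depend on $m$ or $A$. The orbits of $\mathcal P(i/m)$ for the metric $e^{2\phi}g_{p'}$ follow the true orbits to within $Ce^{-2n}\ll\eps$ during $[0,2n]$. So the following event occurs.

\begin{itemize}
\item[$(*)$] For each $1\le i\le m$, during $[0,2n]$ the orbit of $\mathcal P(i/m)$ stays in $W$ and misses $B_j$ for $j\ne i$. It crosses $B_i$ exactly once, before time $n+2$, passing within $\eps/5$ of the centre.
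\end{itemize}

\smallskip\noindent\textbf{Step 3: The probability of $(*)$.}
Fix $\mathcal P,p',B_1,\dots,B_m$. Condition on all $\theta_B$ except $\theta_{B_1},\dots,\theta_{B_m}$, and let $g'$ be the metric obtained by setting these $m$ polynomials to zero. On the event $(*)$, the $i$-th orbit is a $g'$-orbit until it reaches $B_i$, so its entry point is not random. Its exit point, on a transversal hypersurface just beyond $B_i$, is a function of $\theta_{B_i}$ alone. The $g'$-orbit of the exit point must stay in $W$ for time $n-3$. These are $m$ independent conditions.

Rescale $B_i$ by $1/\eps$. The metric is then $\Ocal(\eps)$-close in $C^3$ to a constant one, and the orbit is close to a straight line meeting the ball of radius $\frac14$. By the Jacobi equation, the derivative of the exit position and direction with respect to $\theta=\theta_{B_i}$ is $\eps^{r+1}(L+o(1))$, where
\[
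L\theta=\Big(\int(t_*-t)\,\nabla^\perp(\chi\theta)\,dt,\ \int\nabla^\perp(\chi\theta)\,dt\Big).
\]
The integrals are along the line, and $t_*$ is the exit time. Let $y$ be the coordinate transversal to the line. Taking $\theta=(a+a't)\langle e,y\rangle$ shows that $L$ is onto $\RR^{2d}$, with a bounded right inverse.

So the law of the exit point has density at most $\eps^{-C(r,d)}$. By Lemma~\ref{l:escape}, applied to the flowout of the hypersurface for time $\eps$, each of the $m$ conditions has probability at most $\eps^{-C'(r,d)}e^{-\gamma n}$.

There are $\Ocal(\eps^{-d-1})$ choices for each $B_i$. The total probability is therefore at most
\[
e^{C_3n}\big(\eps^{-C_4}e^{-\gamma n}\big)^m,\qquad C_4=C_4(r,d).
\]
Choose $A\ge1$ with $\gamma A\ge2C_4$, and $m>2C_3/\gamma$. The bound is then at most $e^{(C_3-m\gamma/2)n}$, which tends to $0$.
\end{proof}

\section{Proof of the spectral gap and the resolvent estimate}

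We first compare $\Sigma$ with the sets $Z$. For $v\in S_x\td X$, let $U_v$ be $\nabla^2b_v(x)$ restricted to $v^\perp$, and put $S_v=U_v+U_{-v}$. This operator is symmetric and satisfies $S_v\ge2\kappa_1$.

Let $w\in S_x\td X$ be close to $v$. Let $w'\in W^u(-v)$ be the vector with forward endpoint $w^-$, and put $z=H_{-v}(w')$. Then $z\in Z_{-v}$ if and only if $w\in\Gamma_+$. At the base point of $w'$ we have $\nabla b_w=-\nabla b_{-v}$. Taylor expansion at $x$ gives
\begin{equation}\label{e:stable}
w-v=-S_vz+o(|z|),
\end{equation}
locally uniformly in $v$.

\begin{prop}\label{p:none}
If $g\in\Bcal_0$, there is no undamped sequence.
\end{prop}
\begin{proof}
Suppose there is one, and take $v_h,\tau_h,f,\Sigma$ from Proposition~\ref{p:limit}. The set $Z_v$ contains no line. By Lemma~\ref{l:holmgren} there is a basis $\nu_1,\dots,\nu_d$ of $v^\perp$ with $\dist(s\nu_i,\Sigma)=o(|s|)$.

Given $\eps>0$, choose $R$ such that the segments $\{s\nu_i:|s|\le R\}$ lie within $\eps R$ of $\Sigma$. Put $e_i=S_v^{-1}\nu_i$. By \eqref{e:stable}, for small $h$ the segments $\{se_i:|s|\le R/\tau_h\}$ lie within $C\eps R/\tau_h$ of $Z_{-v_h}$.

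Choose $t>0$ such that $B=d\varphi^t|_{E_u(-v_h)}$ satisfies $\|B\|R/\tau_h=\eps^{-1/2}$, and put $v'=\varphi^t(-v_h)$. For some $i$ we have $|Be_i|\ge c\|B\|$. Since $BZ_{-v_h}=Z_{v'}$, there is a segment centred at $0$, of length at least $c\eps^{-1/2}$, that lies within $C\eps^{1/2}$ of $Z_{v'}$.

The vector $v'$ stays in a fixed compact subset of $SX$. Indeed, $Z_{-v_h}$ contains a point of size at most $C\eps R/\tau_h$. The forward orbit of the corresponding vector of $\Gamma_-$ stays in a fixed compact set, and at time $t$ it is $C\eps^{1/2}$-close to $v'$.

Letting $\eps\to0$, we find $v''$ such that $Z_{v''}$ contains a line. This contradicts $g\in\Bcal_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:criterion}]
We use only that there is no undamped sequence. We claim that there are $\beta,N,h_0>0$ with
\[
\|\td u\|_{\bar H^1_h}\le h^{-N}\|P(i\sigma h)\td u\|_{L^2},\qquad|\sigma|\le\beta,\quad0<h<h_0 .
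\]
Otherwise there are $h_j\to0$, $\sigma_j\to0$ and normalized $\td u_j$ with $\|P(i\sigma_jh_j)\td u_j\|\le h_j^j$. By Proposition~\ref{p:vasy} these give an undamped sequence.

Since $P(z)$ has index $0$, it is invertible at these points. Take $h=1/\Re\lambda$. We find that $R(\lambda)$ has no poles for $|\Im\lambda|\le\beta$ and $\Re\lambda$ large, and that $\|\chi R(\lambda)\chi\|\le C|\lambda|^N$ there. Complex conjugation handles $\Re\lambda<0$.

For $\Im\lambda>0$ and $|\lambda|$ large, the spectral theorem gives
\[
\|R(\lambda)\|\le\frac{C}{|\lambda|\min(1,\Im\lambda)} .
\]
This proves \eqref{e:bound} for $\Im\lambda\ge1/\log|\lambda|$. For the rest we interpolate, as in Burq \cite{Bu}. Given a large $\lambda_0>0$, apply the maximum principle to
\[
e^{-(\lambda-\lambda_0)^2}\,\lambda_0^{-iC_1\lambda}\,\chi R(\lambda)\chi,\qquad C_1=(N+1)/\beta,
\]
on the rectangle $|\Re\lambda-\lambda_0|\le\lambda_0/2$, $-\beta\le\Im\lambda\le1/\log\lambda_0$. The second factor has modulus $\lambda_0^{C_1\Im\lambda}$. So the function is $\Ocal(\lambda_0^{-1}\log\lambda_0)$ on all four sides. Evaluating on $\Re\lambda=\lambda_0$ gives \eqref{e:bound}.
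\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Everything except part (2) follows from Theorem~\ref{t:criterion} and Proposition~\ref{p:generic}. The group $\Gamma$ is convex cocompact, so $\Lambda$ is homeomorphic to its Gromov boundary. The forward endpoints of a trapped horocycle form an arc in $\Lambda$. If $\Gamma$ is free, then $\Lambda$ is totally disconnected, and so $g\in\Bcal_0$. If $\Gamma$ is a closed surface group, then $\Lambda$ is a circle. In that case Proposition~\ref{p:circle} below replaces Proposition~\ref{p:none}.
\end{proof}

\appendix
\section{Limit sets that are circles}

\begin{prop}\label{p:circle}
If $g$ is bunched and $\Lambda$ is homeomorphic to a circle, there is no undamped sequence.
\end{prop}
\begin{proof}
Here $d\ge2$, since $\Lambda\ne\partial_\infty\td X$. By Proposition~\ref{p:none} we may assume that $Z_v$ contains a line for some $v\in K_0$. The forward endpoints of this line, together with $v^-$, form a circle inside $\Lambda$. So they form all of $\Lambda$, and $Z_v$ is exactly a line.

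The set of points $v^-\in\Lambda$ with this property is closed and $\Gamma$-invariant. As $\Gamma$ acts minimally on $\Lambda$, the set $Z_v$ is a line for every $v\in\Gamma_+$.

By \eqref{e:stable} and Lemma~\ref{l:phase}, $\Lambda$ is then a $C^1$ curve in the space of Busemann functions modulo constants. Let $T_v\subset v^\perp$ be the tangent line to $\Gamma_+\cap S_x\td X$ at $v$. The derivative $\dot b_o$ of the Busemann function along $\Lambda$ at $o=v^-$ is $\langle e,y_v\rangle$ plus a constant, where $e$ spans $T_v$. For $v\in K_0$, \eqref{e:stable} gives $T_v=S_vZ_{-v}$.

Suppose there is an undamped sequence. In Proposition~\ref{p:limit}, $\Sigma$ is a line parallel to $T_v$, and every unit vector orthogonal to the line $Z_v$ is an exterior normal of $\supp f$. Lemma~\ref{l:holmgren} forces $d=2$ and $T_v\perp Z_v$.

This orthogonality says that $\dot b_o$ is constant on the union of the geodesics from $o$ to $\Lambda\setminus\{o\}$. It is therefore a property of $o=v^-$ alone. For $v\in K_0$ it reads $\langle S_vZ_{-v},Z_v\rangle=0$, which is symmetric under $v\mapsto-v$. So it holds at every $o\in\Lambda$.

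Normalize all Busemann functions at one base point. The Gromov product is $(a|o)=-\frac12\min(b_a+b_o)$, and the minimum is attained on the geodesic from $o$ to $a$. Its derivative in $o$ along $\Lambda$ is thus the value of $-\frac12\dot b_o$ on that geodesic, which does not depend on $a\in\Lambda$.

Hence, for distinct $a,a'\in\Lambda$, the function $o\mapsto(a|o)-(a'|o)$ is locally constant on $\Lambda\setminus\{a,a'\}$. But it tends to $+\infty$ as $o\to a$. This is a contradiction.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BF} V. Badalucco and L. Franchi, \emph{A simple proof of the fractal uncertainty principle over $\RR^d$}, arXiv:2612.35433.
\bibitem{BD} J. Bourgain and S. Dyatlov, \emph{Spectral gaps without the pressure condition}, Ann. of Math. 187 (2018).
\bibitem{BR} R. Bowen and D. Ruelle, \emph{The ergodic theory of Axiom A flows}, Invent. Math. 29 (1975).
\bibitem{Bu} N. Burq, \emph{Smoothing effect for Schr\"odinger boundary value problems}, Duke Math. J. 123 (2004).
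\bibitem{Co} A. Cohen, \emph{Fractal uncertainty in higher dimensions}, Ann. of Math. 202 (2025).
\bibitem{Cu} T. Cunningham, \emph{Microlocal analysis and spectral gap for complex hyperbolic manifolds}, arXiv:2609.28853.
\bibitem{DZa} S. Dyatlov and J. Zahl, \emph{Spectral gaps, additive energy, and a fractal uncertainty principle}, Geom. Funct. Anal. 26 (2016).
\bibitem{DZ} S. Dyatlov and M. Zworski, \emph{Mathematical theory of scattering resonances}, AMS, 2019.
\bibitem{Ho} L. H\"ormander, \emph{The analysis of linear partial differential operators I}, Springer.
\bibitem{Ik} M. Ikawa, \emph{Decay of solutions of the wave equation in the exterior of several convex bodies}, Ann. Inst. Fourier 38 (1988).
\bibitem{JZZ} L. Jin, A. Zhang and H. Zhang, \emph{Quantitative FUP and spectral gap for quasi-Fuchsian group}, arXiv:2601.19663.
\bibitem{Ka} B. Kalinin, \emph{Non-stationary normal forms for contracting extensions}, arXiv:2006.12662.
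\bibitem{KM} E. Kim and N. Miller, \emph{Semiclassical measures on hyperbolic manifolds}, arXiv:2503.01528.
\bibitem{NZ} S. Nonnenmacher and M. Zworski, \emph{Quantum decay rates in chaotic scattering}, Acta Math. 203 (2009).
\bibitem{Sh} H. S. Shapiro, \emph{Functions with a spectral gap}, Bull. Amer. Math. Soc. 79 (1973).
\bibitem{Tao} Z. Tao, \emph{Spectral gap for surfaces of infinite volume with negative curvature}, arXiv:2403.19550.
\bibitem{Vac} L. Vacossin, \emph{Spectral gap for obstacle scattering in dimension 2}, Anal. PDE 17 (2024).
\bibitem{Va} A. Vasy, \emph{Microlocal analysis of asymptotically hyperbolic and Kerr--de Sitter spaces}, Invent. Math. 194 (2013).
\bibitem{Wa} W. Wang, \emph{Resolvent estimate for asymptotically hyperbolic surfaces without evenness assumption}, arXiv:2609.14914.
\bibitem{Zw} M. Zworski, \emph{Mathematical study of scattering resonances}, Bull. Math. Sci. 7 (2017).
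\end{thebibliography}

\end{document}
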